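# TWO-STEP MELTING FOR AN INTEGER-VALUED MEMBRANE MODEL IN TWO DIMENSIONS

Claude

*Autonomous unpublished manuscript*

The integer-valued membrane model on $\mathbb Z^2$, or Laplacian roughening model, is dual to the gas of disclinations in a planar crystal. The defect theory of melting predicts that it can have two transitions, with a hexatic phase between them. We prove this when the range of the Laplacian, or the core energy of the disclinations, is large. In the three phases the height variance in a box of size $N$ is of order $N^2$, $\log N$ and $1$, respectively. Both critical points are determined up to constant factors. The proofs combine discrete Sobolev estimates with a multiscale reconstruction of Gaussian fields from their fractional parts.

**1. Introduction and main results.** Let $V_N:=[-N,N]^2\cap\mathbb Z^2$. We study random functions $h:V_N\to\mathbb Z$ whose energy penalizes curvature, the basic example being $\frac12\sum_x(\Delta h_x)^2$. Nelson [13] introduced this model as a lattice formulation of the theory of two-dimensional melting due to Kosterlitz, Thouless, Halperin, Nelson and Young [11, 14, 19]. In that theory a crystal melts in two steps. Dislocations unbind first, which turns the solid into a *hexatic*. Disclinations unbind later, which turns the hexatic into a liquid. For the surface $h$, the solid is the phase in which both height and slope are delocalized. In the hexatic only the height is delocalized, and in the liquid neither is. Our aim is to prove that the intermediate phase exists.

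We write $|x|$ for the maximum norm and $B(x,r):=\{y\in\mathbb Z^2:|y-x|\le r\}$. Functions on finite sets are extended by zero, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ refer to $\ell^2(\mathbb Z^2)$. Let $\nabla_if(x):=f(x+e_i)-f(x)$, and let $\nabla^sf$ be the family of all differences $\nabla_{i_1}\cdots\nabla_{i_s}f$. The operator $-\Delta:=\sum_i\nabla_i^*\nabla_i$ has symbol $\mu(p)=\sum_i4\sin^2(p_i/2)$. By Plancherel's theorem, finitely supported $f$ satisfy

$$\|\Delta f\|=\|\nabla^2f\|.\tag{1}$$

Let $\Delta_N$ and $\Delta^2_N$ be the restrictions of the matrices $\Delta$ and $\Delta^2$ to $V_N$, and put $\Gamma_N:=(-\Delta_N)^{-1}$ and $G_N:=(\Delta_N^2)^{-1}$.

Fix $\kappa\ge1$ and an integer $R\ge1$. We consider quadratic forms

$$Q(f)=\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}a(p)|\hat f(p)|^2\,dp$$

with an even symbol $a$ such that

$$\kappa^{-1}\min(R|p|,1)^4\le a(p)\le\kappa\min(R|p|,1)^4 .\tag{2}$$

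The model at inverse temperature $\beta>0$ is the probability measure on $\mathbb Z^{V_N}$ proportional to $\exp(-\beta Q(h)/2)$. We denote its covariance matrix by $\mathcal G_N$ and its variances by $\operatorname{var}_N$. The following examples satisfy (2) with an absolute constant $\kappa$.

- The nearest-neighbor model $Q(h)=\|\Delta h\|^2$, with $R=1$.
- The model of range $R$, $Q(h)=\|\Delta^{(R)}h\|^2$. Here $\Delta^{(R)}:=A-I$, and $Af(x)$ is the average of $f$ over $B(x,R)$ (see Lemma A.3).
- The model with core energy $R^4$, given by $a=(1+R^{-4}\mu^{-2})^{-1}$.

Poisson summation maps the model to a gas of integer charges, the disclinations, with bulk interaction $1/a$. In the third example this is proportional to $\mu^{-2}+R^4$, the elastic interaction plus a core energy. In this picture $\mathcal G_N$ is the screened interaction between infinitesimal test disclinations.

Whether there are two transitions has been debated since the model was proposed. For the nearest-neighbor model on the triangular lattice, the simulations of [17] found two, while those of [9, 10] favor a single first-order transition. Simulations of dislocation gases indicate that the unbinding scenario needs a large core energy [16]. Some condition on $R$ is therefore to be expected.

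The closest rigorous work is by Cipriani, Dan and Hazra [5]. They extend the method of Fröhlich and Spencer [7] to the nearest-neighbor model and prove $\operatorname{var}_N(h_0)\asymp N^2/\beta$ for small $\beta$, together with bounds on Laplace transforms. This establishes the solid phase. They also prove localization at every temperature in dimensions three and four. To our knowledge, no intermediate phase has been established for any model in the class (2).

We begin with four bounds on the covariance. Inequalities between matrices are meant in the sense of quadratic forms.

PROPOSITION 1.1. *There are constants $K,C,c>0$, depending only on $\kappa$, such that the following hold for all $R$ and $N$.*

(a) *If $\beta\le1/(KR^4)$, then $\mathcal G_N\ge c(\beta R^4)^{-1}G_N$.*

(b) *If $\beta\le1/(K\log2R)$, then $\mathcal G_N\ge c\,(\beta R^4\Delta_N^2-e^{-c/\beta}\Delta_N)^{-1}$.*

(c) *If $\beta\ge K/R^4$, then $\operatorname{var}_N\langle\nabla_ih,g\rangle\le Ce^{C/\beta}\|g\|^2$ for all $g$ and $i=1,2$. Moreover, $\mathcal G_N\le Ce^{C/\beta}\,\Gamma_N$.*

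(d) *If $\beta\ge K/\log2R$, then $\mathcal G_N\le CR\,I$.*

For large $R$, the ranges in (b) and (c) overlap. Since $\Delta_N^2\le-8\Delta_N$, the covariance is then bounded on both sides by multiples of $\Gamma_N$, although the Hamiltonian contains no gradient term. This gives our main result.

THEOREM 1.2. *Let $K$ be as above, and let $N\to\infty$ with $Q$ and $\beta$ fixed.*

(a) (Solid.) *If $\beta\le1/(KR^4)$, then $\operatorname{var}_N(h_0)\asymp N^2$ and $\operatorname{var}_N(\nabla_ih_0)\asymp\log N$.*

(b) (Hexatic.) *If $K/R^4\le\beta\le1/(K\log2R)$, then $\sup_{N,x}\operatorname{var}_N(\nabla_ih_x)<\infty$ and*

$$ce^{c/\beta}\le\liminf_{N\to\infty}\frac{\operatorname{var}_N(h_0)}{\log N}\le\limsup_{N\to\infty}\frac{\operatorname{var}_N(h_0)}{\log N}\le Ce^{C/\beta}.$$

(c) (Liquid.) *If $\beta\ge K/\log2R$, then $\sup_{N,x}\operatorname{var}_N(h_x)<\infty$.*

The matrix $\mathcal G_N$ decreases in $\beta$ (Lemma 2.2). The slope and the height thus have critical points

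$$\beta_{\rm slope}:=\sup\Big\{\beta:\sup_{N,i}\operatorname{var}_N(\nabla_ih_0)=\infty\Big\},\qquad\beta_{\rm height}:=\sup\Big\{\beta:\sup_N\operatorname{var}_N(h_0)=\infty\Big\}.$$

THEOREM 1.3. *For every $R\ge1$,*

$$\frac1{KR^4}\le\beta_{\rm slope}\le\frac K{R^4},\qquad\frac1{K\log2R}\le\beta_{\rm height}\le\frac K{\log2R}.$$

*In particular, $0<\beta_{\rm slope}<\beta_{\rm height}<\infty$ for all $R\ge R_0(\kappa)$.*

We do not determine the order of the transitions, or the behavior within a constant factor of either critical point. For $R=1$ we obtain the solid phase, known from [5], and the liquid phase. Whether there is a phase between them in that case remains open.

Our argument loosely resembles the approach of Kurt [12] to the real-valued membrane in four dimensions. She uses discrete $H^2$ estimates to compare the fourth-order problem with one built from the ordinary Laplacian. This allows her to apply a multiscale analysis designed for the planar free field. In two dimensions the logarithmically correlated object is the slope, because by (1) the membrane energy is the free field energy of $\nabla h$. This view of the slope is also used in [5]. We also use comparison and multiscale analysis, but they must now respect the integer constraint.

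For this we use an inequality of Regev and Stephens-Davidowitz [15], previously applied to height functions in [2, 5]. It reduces each bound in Proposition 1.1 to recovering an auxiliary Gaussian field from its values modulo one. The connection between such reconstruction problems and roughening was found by Garban and Sepúlveda [8].

Section 2 contains this reduction. The lower bounds of Proposition 1.1 are proved in Section 3 and the upper bounds in Section 4. The two theorems are deduced in Section 5, and deterministic estimates are collected in the appendices. Unless stated otherwise, $c$ and $C$ are positive constants depending at most on $\kappa$, and they may differ between occurrences. We write $[t]:=\lfloor t+1/2\rfloor$ for the nearest integer, applied coordinatewise to vectors.

**2. Covariance structure and Gaussian fields modulo one.** Let $\Lambda$ be a finite set and $\mathcal Q$ a positive definite form on $\mathbb R^\Lambda$, identified with its matrix. Let $\mathcal G(\mathcal Q)$ be the covariance matrix of the law on $\mathbb Z^\Lambda$ proportional to $e^{-\mathcal Q/2}$. An *estimator from $X$ mod $1$* is a square integrable function of the fractional parts of a random vector $X$ and, possibly, of independent auxiliary randomness.

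Let $X$ be a centered Gaussian vector in $\mathbb R^\Lambda$ with invertible covariance $\Sigma$. Put

$$\Theta(\theta):=\sum_{n\in\mathbb Z^\Lambda}\exp\big(-\tfrac12\langle\theta+n,\Sigma^{-1}(\theta+n)\rangle\big),$$

and let $\Sigma_\theta$ be the covariance of $X$ given $X\equiv\theta$ mod $1$. Then $\Sigma_0=\mathcal G(\Sigma^{-1})$, and differentiation gives

$$\operatorname{Hess}\log\Theta(\theta)=\Sigma^{-1}\Sigma_\theta\Sigma^{-1}-\Sigma^{-1}.\tag{3}$$

The main inequality of [15] states that, for all $\theta,y\in\mathbb R^\Lambda$,

$$\Theta(\theta)^2\Theta(y)^2\le\Theta(0)^2\,\Theta(\theta+y)\,\Theta(\theta-y).\tag{4}$$

The first assertion of the next lemma, and parts (a) and (b) of Lemma 2.2, are known consequences. We include the short proofs.

LEMMA 2.1. *We have $\Sigma_0\le\Sigma_\theta$ for all $\theta$. Consequently, $\Sigma_0\le\operatorname{cov}(\hat X-X)$ for every estimator $\hat X$ from $X$ mod $1$.*

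PROOF. Take logarithms in (4) and expand to second order in $y$. This gives $\operatorname{Hess}\log\Theta(0)\le\operatorname{Hess}\log\Theta(\theta)$, and (3) yields the first claim. Conditioning on $X$ mod $1$ and on the auxiliary randomness shows that $\operatorname{cov}(\hat X-X)\ge E\Sigma_X\ge\Sigma_0$. □

LEMMA 2.2. (a) *$\mathcal G(\mathcal Q)\le\mathcal Q^{-1}$.*

(b) *If $\mathcal Q\le\mathcal Q'$, then $\mathcal G(\mathcal Q')\le\mathcal G(\mathcal Q)$.*

(c) *Let $W$ be centered Gaussian with covariance $\mathcal Q/4\pi^2$. If an estimator $\hat W$ from $W$ mod $1$ satisfies $\operatorname{cov}(\hat W-W)\le\delta\operatorname{cov}(W)$, then $\mathcal G(\mathcal Q)\ge(1-\delta)\mathcal Q^{-1}$.*

PROOF. For (a), use Lemma 2.1 with $\Sigma=\mathcal Q^{-1}$ and $\hat X=0$.

Now take $\Sigma=\mathcal Q/4\pi^2$. By Poisson summation, $\Theta$ is a constant multiple of

$$F_{\mathcal Q}(\theta):=\sum_{h\in\mathbb Z^\Lambda}e^{-\mathcal Q(h)/2+2\pi i\langle h,\theta\rangle}.$$

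Hence

$$4\pi^2\mathcal G(\mathcal Q)=-\operatorname{Hess}\log\Theta(0)=\Sigma^{-1}-\Sigma^{-1}\Sigma_0\Sigma^{-1}.$$

Under the assumption of (c), Lemma 2.1 gives $\Sigma_0\le\delta\Sigma$, and (c) follows.

By (3) and Lemma 2.1, the function $\theta\mapsto F_{\mathcal Q}(\theta+\xi)\exp(2\pi^2\langle\theta,\mathcal G(\mathcal Q)\theta\rangle)$ is log-convex for every $\xi$. Average it over a centered Gaussian $\xi$ with covariance $(\mathcal Q'-\mathcal Q)/4\pi^2$. This preserves log-convexity and replaces $F_{\mathcal Q}(\theta+\xi)$ by $F_{\mathcal Q'}(\theta)$. Taking the Hessian of the logarithm at $0$ gives (b). □

Part (c) is our source of lower bounds. The upper bounds come from the following statement.

LEMMA 2.3. *Let $h$ have law proportional to $e^{-\mathcal Q/2}$ on $\mathbb Z^\Lambda$, and let $\iota:\mathbb R^\Lambda\to\mathbb R^{\Lambda'}$ be a matrix with integer entries. Let $X=J\omega\in\mathbb R^{\Lambda'}$, where $J$ is linear and $\omega$ is a standard Gaussian vector. Suppose that for each $f\in\mathbb R^\Lambda$ there is $w$ with*

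$$\iota f=Jw,\qquad\|w\|^2\le\mathcal Q(f).\tag{5}$$

*Then $\operatorname{cov}(\iota h)\le\operatorname{cov}(\hat X-X)$ for every estimator $\hat X$ from $X$ mod $1$.*

PROOF. Let $\phi$ be centered Gaussian with covariance $\mathcal Q^{-1}$. By (5),

$$\operatorname{var}\langle\iota\phi,g\rangle=\sup_{\mathcal Q(f)\le1}\langle\iota f,g\rangle^2\le\|J^*g\|^2=\operatorname{var}\langle X,g\rangle .$$

We may therefore realize $X$ as $\iota\phi+X'$, with $X'$ Gaussian and independent of $\phi$. Since $\iota$ has integer entries, $X$ mod $1$ is determined by $\phi$ mod $1$ and $X'$. Condition on these two and on the auxiliary randomness. The conditional covariance of $\hat X-X$ is then that of $\iota\phi$ given $\phi$ mod $1$. By Lemma 2.1 it is at least $\iota\mathcal G(\mathcal Q)\iota^*$. □

**3. Binding of defects.** In this section all random fields are functions of an i.i.d. family $(\omega_x)_{x\in\mathbb Z^2}$. A field $X$ is *$r$-local* if $X_x=F((\omega_{x+y})_{|y|\le r})$ for a measurable $F$ not depending on $x$. Such a field is stationary, and its values at sites with mutual distances greater than $2r$ are independent. Both lower bounds follow from one reconstruction result.

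THEOREM 3.1. *There are absolute constants $\sigma\in(0,1)$ and $L_*$ with the following property. Let $s\in\{1,2\}$, let $L_0\ge L_*$ be an integer, and let $W$ be an $L_0$-local centered Gaussian field. Assume that, for all finitely supported $\psi$,*

$$\operatorname{var}(W_0)\le\frac\sigma{\log L_0},\qquad\operatorname{var}\langle W,\psi\rangle\le\sigma\|\nabla^s\psi\|^2+L_0\|\nabla^{s+1}\psi\|^2 .\tag{6}$$

*Then for each $N$ there is an estimator $\hat W$ from $(W_x)_{x\in V_N}$ mod $1$ such that*

$$\operatorname{var}\langle\hat W-W,g\rangle\le L_0^{-2}\|\nabla^sg\|^2\qquad\text{for all }g\in\mathbb R^{V_N}.$$

PROOF OF PROPOSITION 1.1(a) AND (b). Take $s=2$ for (a) and $s=1$ for (b). In both cases $\beta\le1/(K\log2R)$. By (2) and Lemma A.3, there is $C_0=C_0(\kappa)$ such that $Q(f)\le4\pi^2C_0\|\Delta^{(R)}f\|^2$. Put $L_0:=\lfloor\exp(\sigma/(2C_0\beta))\rfloor$ and

$$W:=(C_0\beta)^{1/2}\Delta^{(R)}\xi+L_0^{-1/2}(\nabla^s)^*\xi',$$

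where all coordinates of $\xi$ and $\xi'$ are independent standard Gaussians. Then

$$\operatorname{var}\langle W,f\rangle=C_0\beta\|\Delta^{(R)}f\|^2+L_0^{-1}\|\nabla^sf\|^2\le C\beta R^4\|\nabla^2f\|^2+L_0^{-1}\|\nabla^sf\|^2.\tag{7}$$

Since $L_0\ge\lfloor(2R)^{cK}\rfloor$, a large $K$ ensures that $L_0\ge\max(L_*,R,C\beta R^4)$. It also ensures that $\operatorname{var}(W_0)\le C_0\beta+C/L_0\le\sigma/\log L_0$. The second condition in (6) follows from (7); for $s=2$ we use $\beta R^4\le1/K$.

Let $\mathcal Q(f):=4\pi^2\operatorname{var}\langle W,f\rangle$ on $\mathbb R^{V_N}$, so that $\mathcal Q\ge\beta Q$. By Theorem 3.1 and (7), we have $\operatorname{cov}(\hat W-W)\le L_0^{-1}\operatorname{cov}(W)$ on $V_N$. Lemma 2.2 gives

$$\mathcal G_N\ge\mathcal G(\mathcal Q)\ge\tfrac12\mathcal Q^{-1}.$$

Both claims now follow from (1), (7) and $L_0^{-1}\le2e^{-c/\beta}\le C\beta$. □

To prove Theorem 3.1, we first estimate $W$ by its representative in $[-1/2,1/2)$. The error is a sparse integer-valued field. We do not try to remove it. Instead, we complete it to neutral clusters, one scale at a time. A finitely supported $q$ is called *neutral* if $\langle q,P\rangle=0$ for every polynomial $P$ of degree less than $s$. This notion comes from [7] for $s=1$ and is used in [5] for $s=2$. The scheme is inspired by the renormalization decoder of [3] and the multiscale reconstruction in [1].

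We choose $\sigma$ small first and then $L_*$ large. In the rest of this section, the constants $C$ are absolute and do not depend on these choices. Let $L_{k+1}:=L_k^{11}$. At level $k$ we write

$$L:=L_k,\qquad r_j:=L^{8+j/700}\quad(0\le j\le700),\qquad\rho:=L^9,\qquad D:=L^{10}.$$

The *tests of level $k$ centered at $z$* are the functions

$$\psi(x)=P(x-z)\,\chi_{r_j,r_{j+1}}(x-z),\qquad0\le j<700,$$

where $P\in\{1,x_1,x_2\}$ has degree less than $s$, and $\chi_{r,r'}$ is the logarithmic cutoff of Lemma A.1. They are supported in $B(z,\rho)$. By that lemma,

$$\|\nabla^s\psi\|^2\le\frac C{\log L},\qquad\|\nabla^s\psi\|_\infty\le\frac C{L^8\log L},\qquad\|\nabla^{s+1}\psi\|^2\le CL^{-16}.\tag{8}$$

The *cost* of a finitely supported field is the least number of boxes $B(z,2L)$ needed to cover its support. We write $v\prec v'$ if $v$ has smaller cost than $v'$, or if the costs agree and $v<v'$ at the lexicographically first site where they differ. This is a translation invariant total order.

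Put $n:=[W]$, $Y_0:=W-n$ and $U_0:=-n$. We construct fields satisfying

$$Y_k=W+M_1+\dots+M_k+U_k,\tag{9}$$

where $Y_k$ is a function of $W$ mod $1$, and the $M_j$ and $U_k$ are integer valued.

Given $Y_k$, call $v:B(x,D+\rho)\to\mathbb Z\cap[-L,L]$ an *explanation at $x$* if its cost is at most $11$ and

$$|\langle Y_k-v,\psi\rangle|\le1/3\quad\text{for all tests of level $k$ centered in }B(x,D).$$

Let $v^x$ be the $\prec$-least explanation at $x$, or $0$ if there is none. Set

$$v_k(x):=v^x(x),\qquad Y_{k+1}:=Y_k-v_k,\qquad\tilde U:=U_k-v_k .$$

Split the support of $\tilde U$ into *$\rho$-components* by joining sites at distance at most $\rho$. Let $M_{k+1}$ be the restriction of $\tilde U$ to those components which have diameter at most $D$ and on which $\tilde U$ is neutral. Finally, let $U_{k+1}:=\tilde U-M_{k+1}$. Then (9) holds at level $k+1$.

The value $v_k(x)$ is determined by $Y_k$ on $B(x,D+\rho)$, and $M_{k+1}(x)$ is determined by $\tilde U$ on the same box. By induction, $Y_k$, $M_k$ and $U_k$ are $L_k$-local, and $Y_k(x)$ is determined by $W$ mod $1$ on $B(x,L_k)$. Moreover,

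$$|M_k(x)|,\ |U_k(x)|\le|n_x|+\sum_{j<k}L_j\le|n_x|+L_k/2.\tag{10}$$

Call $x$ *good at level $k$* if the following two conditions hold.

- (G1) $|\langle Y_k-U_k,\psi\rangle|\le1/3$ for all tests of level $k$ centered in $B(x,3D)$.
- (G2) The restriction of $U_k$ to $B(x,3D)$ is bounded by $L$ and has cost at most $11$.

In this case $U_k1_{B(y,D+\rho)}$ is an explanation at $y$, for every $y\in B(x,D)$. We first show that nearby sites make the same choice.

LEMMA 3.2. *If $x$ is good at level $k$, then $v_k=v^x$ on $B(x,D/4)$.*

PROOF. Let $y\in B(x,D/4)$. The supports of $v^x$ and $v^y$ are covered by $22$ boxes of radius $2L$. Since $D/\rho=L$ is large, there is $r\in[D/4,D/2]$ such that both fields vanish on $\{z:r<|z-x|\le r+3\rho\}$. Let $H:=B(x,r)$, and put

$$v':=v^y1_H+v^x1_{H^c}.$$

A test whose support meets $H$ is centered in $B(x,D)\cap B(y,D)$, and $v'=v^y$ on its support. On the support of any other test, $v'=v^x$. Thus $v'$ has all the properties of an explanation at $x$, except possibly the bound on the cost.

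The cost is additive across the empty annulus. Hence $v^y1_H\prec v^x1_H$ would imply $v'\prec v^x$. Then $v'$ would have cost at most $11$, contradicting the minimality of $v^x$. The same exchange in the other direction excludes $v^x1_H\prec v^y1_H$. Therefore $v^x=v^y$ on $H$, and in particular $v_k(y)=v^x(y)$. □

LEMMA 3.3. *If $x$ is good at level $k$, then $U_{k+1}(x)=0$.*

PROOF. We may assume that $\tilde U(x)\ne0$. Let $q:=U_k1_{B(x,D+\rho)}-v^x$. This field is integer valued, and its support is covered by at most $22$ boxes $B(z_l,2L)$. It satisfies $|\langle q,\psi\rangle|\le2/3$ for all tests centered in $B(x,D)$.

The $\rho$-component $T$ of $x$ in the support of $q$ has diameter at most $22(4L+\rho)\le44\rho$. By Lemma 3.2, $q=\tilde U$ on $B(x,D/4)$. Hence $T$ is also the component of $x$ for $\tilde U$, and it remains to show that $q1_T$ is neutral.

There are at most $231$ distances $|z_l-z_{l'}|$ with $l\neq l'$. Each of them lies in $(r_{j-1},r_{j+2}]$ for at most three values of $j$. Choose $1\le j\le698$ such that this interval contains none of them. Then $|z_l-z_{l'}|\le r_{j-1}$ is an equivalence relation.

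Let $Z$ be the union of the boxes in one class, and let $z$ be one of their centers. Then $Z\subset B(z,r_j)$ and $\operatorname{diam}Z\le\rho$, while all other boxes lie outside $B(z,r_{j+1})$. If $Z$ meets $T$, then $z\in B(x,D)$. The tests with index $j$ centered at $z$ then give

$$|\langle q1_Z,P(\cdot-z)\rangle|\le2/3$$

for every monomial $P$ of degree less than $s$. The left side is an integer, so $q1_Z$ is neutral. Since $\operatorname{diam}Z\le\rho$, the field $q1_T$ is the sum of these $q1_Z$. □

Next we check that the neutral clusters hardly affect the tests at later levels.

LEMMA 3.4. *Let $k\ge1$ and assume that $P(M_k(0)\ne0)\le L_k^{-37}$. Then $M_k$ is centered, and for every finitely supported $\psi$ with $\|\nabla^s\psi\|_\infty\le L_k^{-7}$,*

$$E\exp\langle M_k,\psi\rangle\le\exp\big(L_k^{-4}\|\nabla^s\psi\|^2\big).$$

PROOF. Write $M_k=\sum_xM^x$, where $M^x$ is the restriction of $M_k$ to the component whose lexicographically first site is $x$, or $0$ if there is no such component. Each $M^x$ is neutral, is supported in $B(x,L/2)$, and is determined by $\omega$ on $B(x,L)$. Stationarity and neutrality give

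$$EM_k(0)=\sum_xEM^x(0)=E\sum_xM^0(-x)=0 .$$

Let $X_x:=\langle M^x,\psi\rangle$ and $b_x:=\max_{B(x,L)}|\nabla^s\psi|$. By neutrality, Lemma A.2(a) and (10),

$$|X_x|\le L^5b_xZ_x1_{\{M_k(x)\ne0\}},$$

where $Z_x$ is an absolute constant times the average of $1+|n_y|$ over $y\in B(x,L)$. Since $\operatorname{var}(W_y)\le1$, Jensen's inequality bounds each fixed exponential moment of $Z_x$ by an absolute constant.

Split $\mathbb Z^2$ into $\nu:=(2L+1)^2$ classes, within each of which the $X_x$ are independent. Note that $\nu|X_x|\le CZ_x$. Hölder's inequality, the bound $e^t\le1+t+t^2e^{|t|}$ and the Cauchy–Schwarz inequality yield

$$\begin{aligned}\log Ee^{\langle M_k,\psi\rangle}&\le\frac1\nu\sum_x\log Ee^{\nu(X_x-EX_x)}\le\nu\sum_xE\big(X_x^2e^{\nu|X_x|}\big)\\&\le CL^{12-37/2}\sum_xb_x^2\le CL^{-9/2}\|\nabla^s\psi\|^2.\qquad\square\end{aligned}$$

LEMMA 3.5. *For all $k\ge0$, we have $P(U_k(0)\ne0)\le L_k^{-440}$. For all $k\ge1$, we have $P(M_k(0)\ne0)\le L_k^{-37}$.*

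PROOF. By (6), $P(U_0(0)\ne0)\le2L_0^{-1/(8\sigma)}$, which is enough for small $\sigma$. Assume the bounds up to level $k$, and let $\psi$ be a test of level $k$.

By (6) and (8), $\operatorname{var}\langle W,\psi\rangle\le C\sigma/\log L$ once $L_*$ is large. For small $\sigma$ this gives

$$P(|\langle W,\psi\rangle|>1/6)\le2L^{-5000}.\tag{11}$$

Put $\lambda:=36000\log L$. By (8), $2^j\lambda\|\nabla^s\psi\|_\infty\le L_j^{-7}$ for $1\le j\le k$. Hölder's inequality with exponents $2^j$ and Lemma 3.4 therefore give

$$E\exp\Big(\pm\lambda\sum_{j=1}^k\langle M_j,\psi\rangle\Big)\le\exp\Big(\lambda^2\|\nabla^s\psi\|^2\sum_{j\ge1}2^jL_j^{-4}\Big)\le L .$$

Hence (11) also holds with $M_1+\dots+M_k$ in place of $W$. At most $L_{k+1}^2$ tests are centered in $B(0,3D)$. By (9), condition (G1) fails at $0$ with probability at most $L_{k+1}^{-448}$.

Suppose that (G2) fails at $0$. By (10), either $|n_y|>L/2$ for some $y\in B(0,3D)$, or $U_k$ is nonzero at $12$ sites of this box with mutual distances greater than $2L$. The values of $U_k$ at such sites are independent. Lemma 3.3 now gives

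$$P(U_{k+1}(0)\ne0)\le L_{k+1}^{-448}+2L_{k+1}^2e^{-L^2/32}+\big(L_{k+1}^2L_{k+1}^{-40}\big)^{12}\le L_{k+1}^{-440}.$$

Finally, if (G1) holds at $0$ and $U_k$ vanishes on $B(0,3D)$, then $v^0=0$ and $\tilde U(0)=0$. Therefore $P(M_{k+1}(0)\ne0)\le L_{k+1}^{-448}+L_{k+1}^{-38}\le L_{k+1}^{-37}$. □

PROOF OF THEOREM 3.1. Let $\Lambda_0:=V_N$. For $k\ge1$, let $\Lambda_k:=V_{N-L_k}$, which is empty if $L_k>N$. Define $\hat W:=Y_k$ on $\Lambda_k\setminus\Lambda_{k+1}$. This uses $W$ mod $1$ only on $V_N$. By (9),

$$\langle\hat W-W,g\rangle=\sum_{k\ge0}\langle U_k,g1_{\Lambda_k\setminus\Lambda_{k+1}}\rangle+\sum_{k\ge1}\big(\langle M_k,g\rangle-\langle M_k,g1_{V_N\setminus\Lambda_k}\rangle\big).$$

Lemma 3.4, applied to $tg$ with $t\to0$, gives

$$\operatorname{var}\langle M_k,g\rangle\le2L_k^{-4}\|\nabla^sg\|^2.$$

Any $L_k$-local field $X$ satisfies $\operatorname{var}\langle X,f\rangle\le CL_k^2E(X_0^2)\|f\|^2$. By (10) and Lemma 3.5, $EU_k(0)^2\le CL_k^{-218}$ and $EM_k(0)^2\le CL_k^{-16}$. The boundary estimate of Lemma A.2(b) then gives

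$$\begin{aligned}\operatorname{var}\langle U_k,g1_{\Lambda_k\setminus\Lambda_{k+1}}\rangle&\le CL_k^{-216}L_{k+1}^4\|\nabla^sg\|^2,\\\operatorname{var}\langle M_k,g1_{V_N\setminus\Lambda_k}\rangle&\le CL_k^{-10}\|\nabla^sg\|^2 .\end{aligned}$$

The standard deviations of all the terms sum to at most $CL_0^{-2}\|\nabla^sg\|\le L_0^{-1}\|\nabla^sg\|$. □

**4. Screening.** We now prove the upper bounds. They express a form of Debye screening, which for high-temperature Coulomb gases was established by expansion methods in [4, 18]. We apply Lemma 2.3 to the slope for part (c) and to the height for part (d).

In both cases the comparison field is a slowly varying field plus noise that is independent from block to block. The noise may be so large that a single fractional part carries almost no information. A whole block, however, determines the slow field modulo one with a small error. The following result then recovers the integer parts. Its proof adapts minimum-weight decoding [6]; see also [8] for the free field without noise.

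PROPOSITION 4.1. *There are absolute constants $t_*>0$ and $C$ with the following property. Let $s\in\{1,2\}$, let $0<t\le t_*$, and let $\Omega\subset\mathbb Z^2$ be a finite rectangle. Let $\Phi\in\mathbb R^\Omega$ have density proportional to $\exp(-\|\nabla^s\Phi\|^2/2t)$. Let $(\varepsilon_z)_{z\in\Omega}$ be i.i.d. and independent of $\Phi$, with $|\varepsilon_z|\le1/2$ and $E\varepsilon_z^2\le t_*$. Then there is an estimator $\hat\Phi$ from $\Phi+\varepsilon$ mod $1$ with $\operatorname{cov}(\hat\Phi-\Phi)\le CI$.*

PROOF. Let $\Omega'$ be the set of sites within distance $2$ of $\Omega$. Regard $\nabla^s$ as an injective map from $\mathbb R^\Omega$ into the $\mathbb R^{2^s}$-valued functions on $\Omega'$. The covariance of $\nabla^s\Phi$ is $t$ times the orthogonal projection onto the range of this map. As auxiliary randomness, take an independent centered Gaussian $\xi^\perp$ whose covariance is $t$ times the complementary projection. Then $\xi:=\nabla^s\Phi+\xi^\perp$ has i.i.d. coordinates of variance $t$. Put

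$$n:=[\xi+\nabla^s\varepsilon].$$

The value $n_x$ depends only on the independent pairs $(\xi_y,\varepsilon_y)$ with $y\in B(x,2)$.

Order integer-valued fields by their $\ell^1$ norm, breaking ties lexicographically. Let $w\in\mathbb Z^\Omega$ be such that $n+\nabla^sw$ is the least element of the class $n+\nabla^s\mathbb Z^\Omega$. Thus $w$ is a function of $n$.

We observe $\Psi:=\Phi+\varepsilon-m$, where $m:=[\Phi+\varepsilon]$. From it we can compute $[\nabla^s\Psi+\xi^\perp]=n-\nabla^sm$. Subtracting this field from the least element of its class gives $\nabla^s(m+w)$, and hence $m+w$. Therefore

$$\hat\Phi:=\Psi+m+w=\Phi+\varepsilon+w$$

is an estimator. It remains to prove that $\operatorname{cov}(w)\le CI$. Note that $w$ is square integrable, since $\|\nabla^sw\|_1\le2\|n\|_1$.

Fix $y\in\Omega'$, resample $(\xi_y,\varepsilon_y)$, and call the resulting fields $n'$ and $w'$. Join sites at distance $1$, and consider the connected components of $\operatorname{supp}\nabla^sw\cup\operatorname{supp}\nabla^sw'$. By Lemma B.1, the restriction of $\nabla^sw$ or $\nabla^sw'$ to any component belongs to $\nabla^s\mathbb Z^\Omega$.

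On a component disjoint from $B(y,2)$ we have $n=n'$. If $\nabla^sw$ and $\nabla^sw'$ differed on it, exchanging their restrictions would improve one of the two minimizers. Hence $\nabla^s(w-w')$ is supported in the connected set $T$ formed by $B(y,2)$ and the components meeting it.

Deleting $1_T\nabla^sw$ cannot improve the minimizer, so $\|1_T(n+\nabla^sw)\|_1\le\|1_Tn\|_1$. The same holds for $n'$ and $w'$. Consequently,

$$\mathfrak m:=\|1_T\nabla^sw\|_1+\|1_T\nabla^sw'\|_1\le2\|1_Tn\|_1+2\|1_Tn'\|_1,\qquad|T|\le\mathfrak m+25.\tag{12}$$

For $j\ge1$, at most $C_*^j$ connected sets of size at most $j+25$ contain $y$, where $C_*$ is absolute. Let $\lambda:=4\log(2eC_*)$. As $t_*\to0$, the probability that $n_x\ne0$ tends to zero uniformly, while $n_x$ has uniformly Gaussian tails. We can therefore choose $t_*$ so that $E\exp(25\lambda\|n_x\|_1)\le2$ for all $x$.

Hölder's inequality over the $25$ residue classes mod $5$ then gives $E\exp(\lambda\|1_{T'}n\|_1)\le2^{|T'|}$ for every deterministic set $T'$. Together with (12), this yields

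$$P(\mathfrak m=j)\le2C_*^j\,2^{j+25}e^{-\lambda j/4}\le Ce^{-j}.$$

On $\{\mathfrak m=j\}$, the field $\nabla^s(w-w')$ is supported in $B(y,j+25)$ and has $\ell^1$ norm at most $j$. Summing along horizontal lines from either side shows that $w-w'$ is supported in the same box and is bounded by $Cj^2$. The Efron–Stein inequality now gives

$$\operatorname{var}\langle w,f\rangle\le C\sum_y\sum_{j\ge1}e^{-j}j^6\sum_{x\in B(y,j+25)}f(x)^2\le C\|f\|^2.\qquad\square$$

We turn to the comparison field. For part (c), let $s=1$ and $\iota:=\nabla_i$. For part (d), let $s=2$ and let $\iota$ be the identity. We assume the corresponding lower bound on $\beta$. Until $K$ is fixed, the constants $C$ do not depend on it. With $C_1=C_1(\kappa)$ to be chosen in Lemma 4.2, put

$$t:=\frac{C_1}K,\qquad\tau:=\frac{C_1}\beta,\qquad\ell:=\begin{cases}\lceil Ke^{4\pi^2\tau}\rceil,&s=1,\\\lceil R^{1/2}\rceil,&s=2.\end{cases}$$

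Let $S:=\{0,\dots,\ell-1\}^2$ and $S_z:=\ell z+S$. Choose a square $\Omega$ such that $\Lambda':=\bigcup_{z\in\Omega}S_z$ contains $V_{N+2R+1}$. Define $\Pi:\mathbb R^\Omega\to\mathbb R^{\Lambda'}$ by setting, for $z\in\Omega$ and $x\in S$,

$$\Pi\Phi(\ell z+x):=\begin{cases}\Phi_z,&s=1,\\\Phi_z+\ell^{-1}\sum_jx_j\nabla_j\Phi_z,&s=2.\end{cases}$$

Its operator norm is at most $C\ell$.

Let $\Phi$ be as in Proposition 4.1. Independently, let $\eta$ be a centered Gaussian field on $\Lambda'$ whose restrictions to the blocks are i.i.d. Their covariance is $t\Gamma^S+\tau I$ if $s=1$, and $\tau I$ if $s=2$. Here $\Gamma^S$ is the pseudoinverse of the nonnegative graph Laplacian of $S$, that is, the covariance of the mean-zero free field on $S$ with free boundary. Set

$$X:=\Pi\Phi+\eta .$$

LEMMA 4.2. *If $C_1$ is large enough, then $X$ satisfies condition (5) with $\Lambda=V_N$ and $\mathcal Q=\beta Q$.*

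PROOF. Let $f\in\mathbb R^{V_N}$. Write $\iota f=\phi+\zeta$ with $\phi:=A^2\iota f$, which is supported in $\Lambda'$. Lemma A.3 gives

$$R^4\mu^2\hat A^4+(1-\hat A^2)^2\le C\min(R|p|,1)^4.$$

Since $\nabla_i$ is bounded and commutes with $A$, in both cases we obtain

$$R^4\|\nabla^s\phi\|^2+\|\zeta\|^2\le CQ(f).\tag{13}$$

Let $s=1$, and let $\bar\phi_z$ be the average of $\phi$ over $S_z$. Then

$$\nabla_j\bar\phi_z=\ell^{-2}\sum_{x\in S_z}\sum_{l=0}^{\ell-1}\nabla_j\phi(x+le_j),$$

so the Cauchy–Schwarz inequality gives $\|\nabla\bar\phi\|\le\|\nabla\phi\|$. Decompose

$$\iota f=\Pi\bar\phi+(\phi-\Pi\bar\phi)+\zeta.$$

The three terms correspond to the three independent parts of $X$, namely $\Pi\Phi$, the free fields in the blocks, and the white noise. The middle term has mean zero on each block, and the same differences as $\phi$ inside it. We thus have a representation $\iota f=Jw$ with

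$$\|w\|^2\le2t^{-1}\|\nabla\phi\|^2+\tau^{-1}\|\zeta\|^2\le\frac C{C_1}\Big(\frac K{R^4}+\beta\Big)Q(f).$$

Since $K/R^4\le\beta$, this proves (5).

Let $s=2$, and put $\bar\phi_z:=\phi(\ell z)$. A second difference of $\bar\phi$ is a sum of $\ell^2$ second differences of $\phi$, so $\|\nabla^2\bar\phi\|\le\ell^2\|\nabla^2\phi\|$. The interpolation $\Pi$ reproduces affine functions. By Lemma A.2(a), therefore,

$$|\phi-\Pi\bar\phi|\le C\ell^2\max_{B(\ell z,2\ell)}|\nabla^2\phi|\quad\text{on }S_z.$$

Summing over the blocks gives $\|\phi-\Pi\bar\phi\|^2\le C\ell^6\|\nabla^2\phi\|^2$. Using (13) and $\ell\le2R^{1/2}$, we get a representation with

$$\|w\|^2=t^{-1}\|\nabla^2\bar\phi\|^2+\tau^{-1}\|f-\Pi\bar\phi\|^2\le\frac C{C_1}\Big(\frac K{R^2}+\beta\Big)Q(f).$$

This proves (5), since $K/R^2\le K/\log2R\le\beta$. □

LEMMA 4.3. *Let $K$ be large. There are i.i.d. variables $\varepsilon_z\in[-1/2,1/2]$, independent of $\Phi$, such that $E\varepsilon_z^2\le C/K$ and $\Phi+\varepsilon$ mod $1$ is almost surely a function of $X$ mod $1$.*

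PROOF. We describe the construction on one block $S_z$, which we identify with $S$. We define a finite family $(\mathcal L_\alpha)_{\alpha\in\mathcal A}$ of linear forms with integer coefficients such that $\mathcal L_\alpha(\Pi\Phi)=\Phi_z$.

- For $s=1$, take $\mathcal L_xX:=X_x$ for $x\in S$.
- For $s=2$, let $l:=\lceil\ell/2\rceil$ and take $\mathcal L_{x,y}X:=X_x+X_y-X_{x+y}$ for $x,y\in\{0,\dots,l-1\}^2$. These forms cancel the unknown slope of $\Pi\Phi$.

Put $\gamma_\alpha:=\exp(2\pi^2\operatorname{var}(\mathcal L_\alpha\eta))$. Then

$$\frac1{|\mathcal A|}\sum_\alpha\gamma_\alpha e^{2\pi i\mathcal L_\alpha X}=e^{2\pi i\Phi_z}\,\Xi,\qquad\text{where }\ \Xi:=\frac1{|\mathcal A|}\sum_\alpha\gamma_\alpha e^{2\pi i\mathcal L_\alpha\eta}.$$

The left side is a function of $X$ mod $1$. The variable $\Xi$ has mean $1$ and is real analytic in $\eta$, so it is almost surely nonzero. Let $\varepsilon_z:=(2\pi)^{-1}\arg\Xi$, using the principal value. Then $|\varepsilon_z|\le|\Xi-1|$, and it suffices to bound

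$$E|\Xi-1|^2=\frac1{|\mathcal A|^2}\sum_{\alpha,\alpha'}\Big(e^{4\pi^2\operatorname{cov}(\mathcal L_\alpha\eta,\mathcal L_{\alpha'}\eta)}-1\Big).\tag{14}$$

For $s=1$ we use Lemma B.2. The off-diagonal terms of (14) contribute at most $Ct$. If $K$ is so large that $Ct\le1$, the diagonal terms contribute at most

$$\ell^{-2}e^{4\pi^2\tau}(2\ell)^{Ct}\le2\ell^{-1}e^{4\pi^2\tau}\le2/K.$$

For $s=2$, a covariance in (14) vanishes unless the two forms share a site. This happens for a fraction at most $9/l^2\le36/R$ of the pairs. Every covariance is at most $9\tau\le(9C_1/K)\log2R$. For large $K$, (14) is therefore at most

$$36R^{-1}\big((2R)^{C/K}-1\big)\le72C/K.\qquad\square$$

PROOF OF PROPOSITION 1.1(c) AND (d). Fix $K$ so large that the proof of parts (a) and (b) applies, and that Proposition 4.1 applies to $\Phi$ and the variables of Lemma 4.3. Then $\hat X:=\Pi\hat\Phi$ is an estimator from $X$ mod $1$, and $\hat X-X=\Pi(\hat\Phi-\Phi)-\eta$. Lemmas 2.3 and 4.2 give

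$$\operatorname{cov}(\iota h)\le\operatorname{cov}(\hat X-X)\le C\ell^2I+2\operatorname{cov}(\eta).$$

For $s=2$, the right side is at most $C(\ell^2+\tau)I\le CR\,I$. This proves (d).

For $s=1$, Lemma B.2 bounds the trace, and hence the norm, of $\Gamma^S$ by $C\ell^2\log2\ell$. The right side is then at most $C(\ell^3+\tau)I\le Ce^{C/\beta}I$, which is the first claim of (c). For $f\in\mathbb R^{V_N}$, summation by parts gives

$$\langle h,f\rangle=\sum_i\langle\nabla_ih,\nabla_i\Gamma_Nf\rangle,\qquad\|\nabla\Gamma_Nf\|^2=\langle f,\Gamma_Nf\rangle.$$

The second claim follows. □

**5. The three phases.** It remains to estimate the Green's functions in Proposition 1.1. For a positive definite form $\mathcal Q$ we use the variational formula

$$\langle g,\mathcal Q^{-1}g\rangle=\sup_{\psi\ne0}\frac{\langle g,\psi\rangle^2}{\mathcal Q(\psi)}.\tag{15}$$

PROOF OF THEOREM 1.2, THE LOWER BOUNDS. Let $N$ be large. By Lemma A.1 and (1), the following functions are supported in $V_N$ and have the stated properties.

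- $\psi=\chi_{N/4,N}$ satisfies $\psi(0)=1$ and $\|\Delta\psi\|^2\le CN^{-2}$.
- $\psi=x_i\chi_{\sqrt N,N}$ satisfies $\nabla_i\psi(0)=1$ and $\|\Delta\psi\|^2\le C/\log N$.
- $\psi=\chi_{\sqrt N,N}$ satisfies $\psi(0)=1$, $\|\nabla\psi\|^2\le C/\log N$ and $\|\Delta\psi\|^2\le C/N$.

Insert the first two in (15) and use Proposition 1.1(a). This gives the lower bounds in (a). The third, together with Proposition 1.1(b), gives

$$\operatorname{var}_N(h_0)\ge c\Big(\frac{\beta R^4}N+\frac{e^{-c/\beta}}{\log N}\Big)^{-1},$$

which implies the lower bound in (b). □

PROOF OF THE UPPER BOUNDS. The normalized eigenfunctions of $-\Delta_N$ are products of sines, indexed by $m\in\{1,\dots,2N+1\}^2$. They are bounded by $C/N$, and the eigenvalues are at least $c|m|^2/N^2$. Hence

$$\Gamma_N(0,0)\le C\log2N,\qquad(\Gamma_N)^2(0,0)\le CN^2 .\tag{16}$$

Lemma 2.2(a) and (2) give $\mathcal G_N\le C\beta^{-1}G_N$. As in [12], we compare $G_N$ with the convolution square of $\Gamma_N$. For $\psi\in\mathbb R^{V_N}$ we have $\|\Delta\psi\|\ge\|\Delta_N\psi\|$, so $G_N\le(\Gamma_N)^2$. By (16), this proves the height bound in (a). For the slope, (1) and (15) give

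$$(\nabla_i\psi(0))^2\le\Gamma_{N+1}(0,0)\,\|\nabla\nabla_i\psi\|^2\le C\log(2N)\,\|\Delta\psi\|^2 .$$

A second use of (15) completes (a).

The upper bounds in (b) follow from Proposition 1.1(c) and (16). Part (c) follows from Proposition 1.1(d). □

PROOF OF THEOREM 1.3. The bounds on $\beta_{\rm slope}$ follow from Theorem 1.2(a) and Proposition 1.1(c). The logarithmic lower bound on $\operatorname{var}_N(h_0)$ used only $\beta\le1/(K\log2R)$, so it gives the lower bound on $\beta_{\rm height}$. Proposition 1.1(d) gives the upper bound. □

## APPENDIX A: CUTOFFS AND DIFFERENCE ESTIMATES

Fix a smooth $\chi:\mathbb R\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Let $|x|_2$ denote the Euclidean norm. For $r\ge10$ and $r'\ge4r$, define

$$\chi_{r,r'}(x):=\chi\Big(\frac{\log(|x|_2/2r)}{\log(r'/2r)}\Big),\qquad\chi_{r,r'}(0):=1.$$

This function equals $1$ on $B(0,r)$ and vanishes for $|x|\ge r'$.

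LEMMA A.1. *Let $P\in\{1,x_1,x_2\}$ have degree $d$, let $\psi:=P\chi_{r,r'}$, and let $d<j\le3$. Then*

$$\|\nabla^j\psi\|_\infty\le\frac C{r\log(r'/r)},\qquad\|\nabla^j\psi\|^2\le\frac C{\log(r'/r)} .$$

*If $j\ge d+2$, then also $\|\nabla^j\psi\|^2\le Cr^{-2}$.*

PROOF. A difference of order $j$ is an average of derivatives of order $j$ at points within distance $j$. Since $j>d$, at least one derivative falls on the cutoff. Also $\log(r'/2r)\ge\frac12\log(r'/r)\ge\log2$. It follows that

$$|\nabla^j\psi(x)|\le\frac{C|x|^{d-j}}{\log(r'/r)}\,1_{\{r\le|x|\le2r'\}}.$$

This implies all three bounds. □

LEMMA A.2. *Let $s\in\{1,2\}$ and $r\ge1$.*

(a) *For every $\psi:\mathbb Z^2\to\mathbb R$ and $x\in\mathbb Z^2$, there is a polynomial $P$ of degree less than $s$ such that $|\psi-P|\le Cr^s\max_{B(x,2r)}|\nabla^s\psi|$ on $B(x,r)$.*

(b) *If $r$ is an integer and $g\in\mathbb R^{V_N}$, then $\|g1_{V_N\setminus V_{N-r}}\|\le Cr^s\|\nabla^sg\|$.*

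PROOF. For (a), take $P=\psi(x)$ if $s=1$, and $P(y)=\psi(x)+\sum_i(y-x)_i\nabla_i\psi(x)$ if $s=2$. Then sum differences $s$ times along shortest paths from $x$.

For (b), cover $V_N\setminus V_{N-r}$ by four strips of width $r$ along the sides of $V_N$. On each line crossing a strip, $g$ vanishes beyond the corresponding side. Hence each of its values in the strip is a combination of the first $r$ differences of order $s$ on that line that involve sites of $V_N$. The coefficients are at most $r^{s-1}$. Apply the Cauchy–Schwarz inequality and sum over the strip. This is the argument of [12, Lemmas A.2 and A.3], restricted to a strip. □

LEMMA A.3. *The symbol $\hat A$ of the averaging operator $A$ satisfies, with absolute constants,*

$$c\min(R|p|,1)^2\le1-\hat A(p)\le C\min(R|p|,1)^2,\qquad|\hat A(p)|\le\min\Big(1,\frac C{R|p|}\Big).$$

PROOF. We have $\hat A(p)=d(p_1)d(p_2)$, where

$$d(u)=\frac1{2R+1}\sum_{|j|\le R}\cos(ju)=\frac{\sin((2R+1)u/2)}{(2R+1)\sin(u/2)}.$$

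The two expressions give the two upper bounds.

If $|u|\le\pi/2R$, then $1-d(u)^2$ is the average of $1-\cos((j-j')u)$ over $|j|,|j'|\le R$, and so is at least $cR^2u^2$. If $\pi/2R\le|u|\le\pi$, then $|\sin(u/2)|\ge1/(\sqrt2R)$, so $|d(u)|\le1/\sqrt2$. Applying these bounds to the coordinate of $p$ with the larger modulus gives the lower bound. □

## APPENDIX B: GRADIENTS AND GREEN'S FUNCTIONS ON RECTANGLES

LEMMA B.1. *Let $s\in\{1,2\}$, let $\Omega$ be a finite rectangle, and let $w\in\mathbb Z^\Omega$. Let $T\subset\mathbb Z^2$ be such that no site of $T\cap\operatorname{supp}\nabla^sw$ is at distance $1$ from a site of $\operatorname{supp}\nabla^sw\setminus T$. Then $1_T\nabla^sw\in\nabla^s\mathbb Z^\Omega$.*

PROOF. Let $\Omega_i:=\Omega\cup(\Omega-e_i)$, which is again a rectangle. Suppose that $g_i\in\mathbb Z^{\Omega_i}$ satisfy $\nabla_2g_1=\nabla_1g_2$. Then $(g_1,g_2)$ is the gradient of an integer-valued function on $\mathbb Z^2$. This function is constant on the connected set $\Omega^c$, and therefore $(g_1,g_2)\in\nabla\mathbb Z^\Omega$.

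The relation $\nabla_2g_1(x)=\nabla_1g_2(x)$ involves only the sites $x$, $x+e_1$ and $x+e_2$, whose mutual distances are $1$. For $g=\nabla w$, it is thus preserved under multiplication by $1_T$. This proves the case $s=1$.

For $s=2$, apply the case $s=1$ to $\nabla_iw\in\mathbb Z^{\Omega_i}$. We obtain $g_i\in\mathbb Z^{\Omega_i}$ with $\nabla_jg_i=1_T\nabla_j\nabla_iw$ for $j=1,2$. Then $\nabla_2g_1=\nabla_1g_2$, and the first paragraph completes the proof. □

LEMMA B.2. *There are absolute constants $u_0,C>0$ such that, for all $\ell\ge1$, $x\in S$ and $0\le u\le u_0$,*

$$\Gamma^S(x,x)\le C\log2\ell,\qquad\ell^{-2}\sum_{y\in S}\big(e^{u|\Gamma^S(x,y)|}-1\big)\le Cu .$$

PROOF. The mean-zero Green's function of the torus $(\mathbb Z/2\ell\mathbb Z)^2$ is

$$\gamma(x)=\sum_{m\in(-\ell,\ell]^2\cap\mathbb Z^2,\ m\ne0}\frac{e^{i\pi m\cdot x/\ell}}{4\ell^2\mu(\pi m/\ell)} .$$

We have $\Gamma^S(x,y)=\sum_{y'}\gamma(x-y')$, where $y'$ runs over the four images of $y$ under the reflections $y_i\mapsto-1-y_i$. The Fourier coefficients of $\gamma$ are at most $C|m|^{-2}$, which gives the first bound.

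Let $j\ge2$ and $j':=j/(j-1)$. By the Hausdorff–Young inequality, the $L^j$ norm of $\gamma$ for the uniform probability measure is at most

$$C\Big(\sum_{m\ne0}|m|^{-2j'}\Big)^{1/j'}\le Cj.$$

Hence $\ell^{-2}\sum_y|\Gamma^S(x,y)|^j\le(Cj)^j$ for all $j\ge1$. Summing the exponential series gives the second bound. □
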